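# Subexponential checking is enough for the lonely runner conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a minimal counterexample to the lonely runner conjecture with $n$ speeds, normalised to have greatest common divisor 1, has all its speeds at most $\exp(n^{5/6+o(1)})$. The bound of Malikiosis, Santos and Schymura, on which the recent computer proofs build, is about $n^{2n}$. The proof uses a new inverse theorem, valid for every set of speeds. If lonely times at distance $K/n$ are rare, then they are already rare for the speeds lying in one generalised arithmetic progression of logarithmic rank and quasi-polynomial size.

## 1. Introduction

Write $\|x\|$ for the distance from $x$ to $\mathbb Z$, and $\mu$ for Lebesgue measure on $\mathbb R/\mathbb Z$. For a finite set $V$ of positive integers, called speeds, put
$$\mathrm{ML}(V)=\max_t\min_{v\in V}\|vt\|,\qquad \mathcal L_\delta(V)=\{t\in\mathbb R/\mathbb Z:\|vt\|>\delta\text{ for all }v\in V\}.$$
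The lonely runner conjecture $\mathrm{LRC}(n)$ of Wills and Cusick says that $\mathrm{ML}(V)\ge 1/(n+1)$ whenever $|V|=n$.

**Previous results.** Assume $\mathrm{LRC}(n-1)$. Tao [17] proved that it suffices to check $\mathrm{LRC}(n)$ for speeds up to $n^{O(n^2)}$; see also Giri and Kravitz [9]. Malikiosis, Santos and Schymura [13] lowered this to $\binom{n+1}{2}^{n-1}$. Rosenfeld [15] combined their bound with computations modulo primes to settle eight and nine runners. Refinements of his method have reached fifteen runners [18, 16, 1]. To my knowledge, no bound of the form $n^{o(n)}$ was known.

For general $n$, the union bound gives $\mathrm{ML}(V)\ge 1/(2n)$. After work of Tao [17] and Bedert [6], Hu and Jing [11] improved this by a constant factor. Little was known about the structure of a counterexample. Random sets satisfy the conjecture [7], a counterexample satisfies a short linear relation [5], and large additive dimension gives a gain over the union bound [6].

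**New results.**

**Theorem 1.** There is an absolute constant $C$ such that the following holds for $n\ge C$. Assume $\mathrm{LRC}(n-1)$. If $|V|=n$, $\gcd V=1$ and $\mathrm{ML}(V)\le 1/(n+1)$, then
$$\max V\le \exp\big(Cn^{5/6}\log^7 n\big).$$

The theorem covers tight instances as well as counterexamples. After enlarging $C$ to handle small $n$ by [13], the conjecture is equivalent to its restriction to speeds of this size. The bound on the product of the speeds used in [15] drops from $\exp((2+o(1))n^2\log n)$ to $\exp(n^{11/6+o(1)})$.

The next two results assume no case of the conjecture.

**Theorem 2.** For all $K,\varepsilon>0$ there are $C,\varepsilon'>0$ with the following property. Let $|V|=n\ge C$ and $0<\delta\le K/n$, and suppose $\mu(\mathcal L_\delta(V))\le\varepsilon'$. Then there are rationals $b_1,\dots,b_R$, with $R\le C\log n$, such that
$$V_0=V\cap\Big\{\sum_i m_ib_i:\ m_i\in\mathbb Z,\ |m_i|\le \exp(\log^Cn)\Big\}$$
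satisfies $\mu(\mathcal L_\delta(V_0))\le\varepsilon$.

The *additive dimension* of a set is the largest size of a subset whose subset sums are all distinct.

**Corollary 3.** There is an absolute $c>0$ such that, if $\mathrm{ML}(V)\le\delta\le K/n$ and $n$ is large in terms of $K$, one can take $|V_0|\ge(1+c)/(2\delta)$, with $C=C(K)$. Consequently $\mathrm{ML}(V)>K/n$ whenever every subset of at least $n/(2K)$ speeds has additive dimension greater than $(\log n)^{C'(K)}$.

In particular, a large counterexample has more than half of its speeds in a set of polylogarithmic additive dimension.

These results do not prove the conjecture, and their constants are too large to help present computations. Theorem 1 and Corollary 3 use the theorem of Hu and Jing stated below. Theorem 2 does not.

**Outline.** For Theorem 2 we show that the speeds outside a small progression visit the origin almost independently, up to clumping, so they cannot complete a covering. For Theorem 1 we enlarge the progression in rounds. If too many rounds absorb few speeds, we apply $\mathrm{LRC}(n-1)$ to the absorbed speeds together with some auxiliary speeds. A random perturbation of the resulting time is then lonely for $V$.

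## 2. Tools

We use four known results.

* **Hu–Jing [11, stated after Theorem 1.1].** There is an absolute $\kappa_0>0$ such that $\mu(\mathcal L_{1/(2f)}(F))\ge\kappa_0$ for every set $F$ of $f\ge2$ speeds.
* **Bazzi [4].** The probability that a CNF formula with $S$ clauses is satisfied changes by at most $\varepsilon$ if independent uniform bits are replaced by $k$-wise independent uniform bits, provided $k\ge C\log^2(S/\varepsilon)$.
* **Local lemma [2, proof of Lemma 5.1.1].** Suppose events $A_i$ with a dependency graph satisfy $\mathbb P(A_i)\le x_i\prod_{j\sim i}(1-x_j)$, where $0\le x_i<1$. Then $A_i$ has probability at most $x_i$ conditional on the failure of any collection of the other events.
* **Selberg's majorant [14, Ch. 1].** The indicator of an arc of length $2\delta$ is majorised by a trigonometric polynomial of degree at most $n$ and mean $2\delta+1/(n+1)$.

**Forms.** Put $e(x)=e^{2\pi ix}$. Let $W\subseteq\mathbb R^R$ be a rational subspace. A *form* on $W$ is a linear functional $\phi$ that is rational on rational points, and $|\phi|$ denotes its Euclidean norm on $W$. A form on $\mathbb R^R$ has *height at most $H$* if it equals $q^{-1}\sum m_ix_i$ with integers $1\le q\le H$ and $|m_i|\le H$.

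We write $\mathbb P_W$ for the uniform distribution on $W/L(W\cap\mathbb Z^R)$, where $L$ is sufficiently divisible. For a line $W=\mathbb Rb$, this is the average over time $t$ at the point $tb$.

Let $\Gamma\subseteq W\cap\mathbb Z^R$ be a lattice spanning $W$. The *order* of $\phi$ on $\Gamma$ is the least $q\ge1$ with $q\phi(\Gamma)\subseteq\mathbb Z$. A *uniform* $\gamma\in\Gamma$ means one uniform modulo $L\Gamma$. Its $p$-adic components $\gamma_p$ are independent. The value $\phi(\gamma)\bmod 1$ is uniform on $q^{-1}\mathbb Z/\mathbb Z$ and depends only on the $\gamma_p$ with $p\mid q$.

**Noise.** Let $\zeta$ have density proportional to $\int_{|x|}^\infty y^{-5}\sin^6y\,dy$. It is symmetric and unimodal, with finite variance. The derivative of its density is a multiple of $\sin x\,(\sin x/x)^5$, so $\mathbb E\,e(\xi\zeta)=0$ for $|\xi|\ge1$.

*Noise of scale $\rho$* on $W$ is $u=\rho\sum\zeta_ie_i$, where $(e_i)$ is an orthonormal basis and the $\zeta_i$ are independent copies of $\zeta$. Then $\mathbb E\,\phi(u)^2=O(\rho^2|\phi|^2)$, and
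$$\mathbb E\,e(\phi(u))=0\quad\text{if }\rho|\phi|\ge R.\tag{1}$$
Sums of independent symmetric unimodal variables are symmetric and unimodal, so $\phi(u)$ is too.

## 3. A comparison lemma

The following lemma says that very long linear relations have almost no effect on the measures we study. Put $H^+=\exp(\log^8H)$.

**Lemma 4.** Let $H\ge 2^R$ be large and let $0\ne b\in\mathbb Z^R$. There is a subspace $W^*\ni b$, defined as the orthogonal complement of some integer vectors of length at most $H^+$, with the following property.

Let $\mathcal E$ be an intersection of at most $H$ conditions $\phi(x)\in J\pmod 1$, where each $J$ is an arc and each $\phi$ has height at most $H$ and satisfies $\phi(b)\ne0$. Then every rational subspace $W$ with $b\in W\subseteq W^*$ satisfies
$$|\mathbb P_W(\mathcal E)-\mathbb P_{\mathbb Rb}(\mathcal E)|\le 1/H.$$

*Proof.* Start with $W^*=\mathbb R^R$. While some integer vector $m\perp b$ has a nonzero projection to $W^*$ of length at most $H^+/R$, replace $W^*$ by $W^*\cap m^\perp$. These projections are the Gram–Schmidt vectors of the chosen $m$. After subtracting integer combinations of earlier vectors, each chosen $m$ therefore has length at most $H^+$.

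Put $\Gamma=W^*\cap\mathbb Z^R$. Let $x$ have law $\mathbb P_W$, and put $y=x+u$, where $u$ is independent noise of scale $H^{-5}$ on $W^*$. Each $\phi(x)$ is uniform modulo 1. So replacing $x$ by $y$ changes the probability of $\mathcal E$ by at most $\sum_\phi2\mathbb E|\phi(u)|=O(H^{-2})$.

For $Q\le H^+/H^7$, the point $y$ is exactly uniform modulo $Q\Gamma$. Indeed, a nontrivial character has the form $e(m\cdot y/Q)$, where $m\in\mathbb Z^R$ has nonzero projection to $W^*$. If $m\cdot b\ne0$, its average over $x$ vanishes. Otherwise the projection is longer than $H^+/R$, and its average over $u$ vanishes by (1).

Write $y=y_0+\gamma$, with $y_0$ in a fixed fundamental domain and $\gamma\in\Gamma$, and condition on $y_0$. For each prime $p\le H$, let $\gamma_p$ be the residue of $\gamma$ modulo $p^{\lfloor\log_pH\rfloor}\Gamma$. Any $k=\lfloor\log^{6.5}H\rfloor$ of these residues are independent and uniform. Each condition in $\mathcal E$ involves at most $\log_2H$ of them.

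Number the values of $\gamma_p$ as $0,\dots,A_p-1$, where $A_p\le H^R$. Encode $\gamma_p$ by the first $\lceil(R+3)\log_2H\rceil$ binary digits of $(\gamma_p+\theta_p)/A_p$, with the $\theta_p$ independent and uniform in $[0,1)$. These bits are uniform and $k$-wise independent. They determine all the $\gamma_p$ except with probability at most $H^{-2}$.

Each condition now involves $O(\log^3H)$ bits, so $\mathcal E$ becomes a CNF formula with $\exp(O(\log^3H))$ clauses. By Bazzi's theorem, $\mathbb P_W(\mathcal E)$ is within $O(H^{-2})$ of a number that does not depend on $W$. ∎

## 4. The inverse theorem

Fix $K$, let $n$ be large, and let $\delta\le K/n$. We abbreviate $\mathcal L_\delta$ to $\mathcal L$, and say that $v$ is *hit* at time $t$ if $\|vt\|\le\delta$. We regard a subset $B\subseteq V$ also as a vector. Let $\langle B\rangle_H$ be the set of $v\in V$ that equal $\phi(B)$ for some form $\phi$ of height at most $H$.

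### 4.1 Reduction to a rational span

**Proposition 5.** For every $\varepsilon_1>0$ there is $C=C(K,\varepsilon_1)$ such that, for $n\ge C$, there are a nonempty $B\subseteq V$ and a number $H$ with
$$|B|\le C\log n,\qquad \log^3n\le\log H\le\log^Cn,$$
$$\mu(\mathcal L(V))\ge e^{-3K}\mu(\mathcal L(\langle B\rangle_H))-\varepsilon_1 .$$

The first step adapts the doubling argument for two-query codes [8], which is related to fractional Sylvester–Gallai theorems [3]. The third step is modelled on Whitney's broken circuit cancellation.

*Proof.* Choose an integer $k$ large in terms of $K$ and $\varepsilon_1$, and then choose $\eta>0$ sufficiently small.

**Step 1: doubling.** Given $B_0\subseteq V$, join $v,w\in V$ if there is an integer relation
$$av+a'w=\sum_{b\in B_0}m_bb,\qquad aa'\ne0,$$
with all coefficients at most $n$ in absolute value. Let $d$ be the distance in this graph. Given an integer $r\ge0$, order $V$ by decreasing size of the ball of radius $r$ about each vertex, breaking ties arbitrarily.

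Call $T\subseteq V$ *exceptional* if there are $v\in T$ and a speed $w$ preceding all of $T$ such that:

* $d(v,w)>2r$; and
* some integer relation on $T\cup\{w\}$, with coefficients bounded by $n$, involves both $v$ and $w$.

We claim that $B_0$ and $r$ can be chosen so that, for each $j\le k$, at most $\eta n^j$ sets of size $j$ are exceptional.

Start with a singleton $B_0$ and $r=0$. If the claim fails for $j$, then some $(j-1)$-set $T'$ has more than $\eta n$ elements $v$ witnessing that $T'\cup\{v\}$ is exceptional. Replace $(B_0,r)$ by $(B_0\cup T',r+1)$. Each such $v$ becomes adjacent to its $w$. Its new ball contains the old balls about $v$ and $w$, which are disjoint, and the second is at least as large as the first.

Thus more than $\eta n$ balls double, and none shrinks. The sum of the binary logarithms of the ball sizes is at most $n\log_2n$, so the process stops within $\eta^{-1}\log_2n$ steps. Fix the resulting graph, radius and order.

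**Step 2: independence.** Start with $B=B_0$ and $H=\exp(\log^3n)$, and write $F=\langle B\rangle_H$. Call $T\subseteq V\setminus F$ *free* if no integer relation on $B\cup T$ with coefficients bounded by $H^+$ involves an element of $T$.

Suppose that, for some $j\le k$, more than $\eta n^j$ sets of size $j$ are not free. Then for some $(j-1)$-set $T'$, replacing $(B,H)$ by $(B\cup T',H^+)$ adds more than $\eta n$ elements to $F$. After at most $1/\eta$ replacements this no longer happens. The resulting $B$ and $H$ satisfy the stated bounds.

Let $\Delta$ be the family of free sets of size at most $k$ that have no exceptional subset. It is closed under taking subsets. For $j\le k$, it omits at most $(k+1)\eta n^j$ of the $j$-subsets of $V\setminus F$. Our choice of $k$ and $\eta$ therefore ensures that
$$\sum_{T\subseteq V\setminus F,\ T\notin\Delta}\Big(\frac{2K+1}{n}\Big)^{|T|}\le\frac{\varepsilon_1}3.\tag{2}$$

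**Step 3: inclusion–exclusion.** For $v\notin F$, let $I_v$ be the event that $v$ is hit and no earlier $w\notin F$ with $d(v,w)\le2r$ is hit. Put $X=\{v:I_v\text{ holds}\}$. Then $X$ is empty exactly when no speed outside $F$ is hit. Define
$$S=\sum_{T\in\Delta,\ T\subseteq X}(-1)^{|T|}.$$
If $X=\emptyset$, then $S=1$. Otherwise let $w$ be the first element of $X$. Adding or removing $w$ cancels all terms except those with $w\notin T$, $T\in\Delta$ and $T\cup\{w\}\notin\Delta$.

For such a term, $d(v,w)>2r$ for all $v\in T$, because $I_v$ holds and $w$ is hit. Since $T$ is free and not exceptional, $T\cup\{w\}$ has no nonzero relation with coefficients bounded by $n$. Integrating a product of Selberg majorants, we see that all its elements are hit with probability at most $((2K+1)/n)^{|T|+1}$. The set $T\cup\{w\}$ determines $w$, so (2) gives
$$\mathbb E\,|S-1_{X=\emptyset}|\le\varepsilon_1/3.\tag{3}$$

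**Step 4: the main terms.** If $d(v,w)\le2r$, following a path expresses $w$ as a form in $(B_0,v)$ of height at most $(2n)^{2r}\le H$. Fix one such expression for each pair. Also fix an expression in $B$ of height at most $H$ for each element of $F$.

For $T\in\Delta$, apply Lemma 4 to the vector $(B,T)$ and the event $\mathcal L(F)\cap\bigcap_{v\in T}I_v$. Since $T$ is free, $W^*$ contains $W=\mathbb RB\times\mathbb R^T$. Under $\mathbb P_W$, conditional on the first component $tB$, the events $I_v$ are independent. Their conditional probabilities $p_v(t)\le2\delta$ do not depend on $T$. Hence
$$\mathbb E[1_{\mathcal L(F)}S]=\mathbb E_t\Big[1_{\mathcal L(F)}(t)\sum_{T\in\Delta}(-1)^{|T|}\prod_{v\in T}p_v(t)\Big]+O(n^k/H).$$
By (2), the inner sum is within $\varepsilon_1/3$ of $\prod_{v\notin F}(1-p_v(t))$, which is at least $e^{-3K}$. Together with (3), this proves the proposition. ∎

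### 4.2 Clearing denominators

The elements of $F$ may have many different denominators, so $F$ need not lie in a small progression.

**Proposition 6.** Let $B,H$ be as above and put $F=\langle B\rangle_H$. There are an integer $D$ and a set $F_0\subseteq F$ of integer combinations of the numbers $b/D$, $b\in B$, with coefficients bounded by $\exp(\log^9H)$, such that
$$\mu(\mathcal L(F))\ge\alpha e^{-4K/\alpha}-o(1),\qquad\text{where }\alpha=\mu(\mathcal L(F_0)).$$
The main term is read as 0 when $\alpha=0$.

*Proof.* Put $R=|B|$, and write each $v\in F$ as $\phi_v(B)$ with $\phi_v$ of height at most $H$. By Lemma 4, we may compute both measures under $\mathbb P_{W^*}$, with error $o(1)$. Put $\Gamma=W^*\cap\mathbb Z^R$.

Call a prime *popular* if it divides more than $n/\log^2H$ of the denominators of the $\phi_v$. There are at most $2\log^3H$ popular primes. Let $D$ be the product of $p^{\lfloor\log_pH\rfloor}$ over them. Let $q_v$ be the order of $\phi_v$ on $D\Gamma$, and put $F_0=\{v:q_v=1\}$.

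For $v\in F_0$, the form $D\phi_v$ agrees on $W^*$ with an integer vector. Reducing this vector modulo those defining $W^*$ makes its length at most $DRH+RH^+$. So $F_0$ has the required shape.

No popular prime divides any $q_v$. Thus the numbers $n_p=\#\{v:p\mid q_v\}$ satisfy
$$\sum_pn_p^2\le\frac{n}{\log^2H}\cdot n\log_2H=o(n^2).\tag{4}$$

Write the random point as $x=x_0+\gamma$, with $x_0$ in a fundamental domain for $D\Gamma$ and $\gamma\in D\Gamma$ uniform. A speed $v$ is hit exactly when some $\xi\in q_v^{-1}\mathbb Z$ satisfies
$$|\phi_v(x_0)-\xi|\le\delta\quad\text{and}\quad\phi_v(\gamma_p)+\xi\in\mathbb Z_p\ \text{ for all }p\mid q_v.$$
We then say that $v$ is hit *through* $\xi$. Call $(v,\xi)$ and $(w,\xi')$ *equivalent* if $(\phi_v,\xi)$ and $(\phi_w,\xi')$ are proportional, with the forms restricted to $W^*$.

One prime at a time, we give every speed its own independent copy of $\gamma_p$. At the step for $p$, condition on everything except the $p$-components. For $p\mid q_v$, let $S_{v,\xi}$ be the set of values of $\gamma_p$ for which $v$ is hit through $\xi$. For fixed $v$ these sets are disjoint. Within an equivalence class they are nested.

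Let $a_\lambda$ be the largest probability of a set in the class $\lambda$. Before the step, none of these speeds is hit with probability at least $1-\sum a_\lambda$. After the step, that probability is at most
$$\prod_\lambda(1-a_\lambda)\le1-\sum_\lambda a_\lambda+\sum_{\lambda\ne\lambda'}a_\lambda a_{\lambda'}.$$

We claim that, for fixed $v,w$ (possibly equal), the sum of $\mathbb P(S_{v,\xi})\mathbb P(S_{w,\xi'})$ over inequivalent pairs has expectation at most $4\delta^2$.

This expectation is the probability that $v$ and $w$ are hit through inequivalent pairs, when $v$ uses $\gamma$ and $w$ uses $\gamma$ resampled at a certain set of primes. Let $q$ be the part of $q_w$ supported on those primes. Averaging over the resampling gives
$$\frac1q\,\mathbb E\,\#\big\{(i,i')\in\mathbb Z\times q^{-1}\mathbb Z:\ |\phi_v(x)-i|\le\delta,\ |\phi_w(x)-i'|\le\delta,\ (\phi_v,i)\not\parallel(\phi_w,i')\big\}.$$
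If the forms are not proportional, their values are independent and this equals $4\delta^2$.

Suppose instead that $\phi_w=a\phi_v$, where necessarily $a>0$. We argue as in the distinct-centre estimate of [11, §3]. Let $G(y)$ be the length of the overlap of intervals of radii $\delta$ and $\delta/a$ whose centres differ by $y$. The differences $i-i'/a$ form a lattice $\theta\mathbb Z$, and each occurs $\theta aq$ times per unit length. Since $G$ is even and nonincreasing in $|y|$, the expression equals
$$a\theta\sum_{j\ne0}G(j\theta)\le a\int G=4\delta^2.$$
This proves the claim.

By (4), all the steps together raise the probability that no speed is hit by at most $4\delta^2\sum n_p^2=o(1)$.

After the last step, the speeds are independent given $x_0$. Each $v\in F\setminus F_0$ is hit with conditional probability $\pi_v\le1/2+2\delta\le2/3$, and $\mathbb E\sum\pi_v\le2K$. Also $\prod(1-\pi_v)\ge\exp(-2\sum\pi_v)$. The event $\mathcal L(F_0)$ depends only on $x_0$, and Jensen's inequality on this event completes the proof. ∎

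**Proof of Theorem 2.** Apply Propositions 5 and 6 with
$$\varepsilon_1=\varepsilon'=\tfrac13\,\varepsilon\, e^{-3K-4K/\varepsilon}.$$
If $\mu(\mathcal L(F_0))>\varepsilon$, they give $\mu(\mathcal L(V))\ge2\varepsilon'-o(1)$, a contradiction. Take the numbers $b/D$ as generators, so that $V_0\supseteq F_0$. ∎

**Proof of Corollary 3.** Apply Theorem 2 with $\varepsilon=c=\kappa_0/2$, and put $f=|V_0|$. The union bound gives $f\ge2$. By Hu–Jing,
$$c\ge\mu(\mathcal L_\delta(V_0))\ge\kappa_0-\max(0,2f\delta-1).$$
Thus $2f\delta\ge1+c$. If $d$ elements of $V_0$ have distinct subset sums, then $2^d\le(2n\exp(\log^Cn)+1)^R$. Hence $d=O(\log^{C+1}n)$. ∎

## 5. Proof of Theorem 1

Let $V$ be as in the theorem, with $n$ large, and put $\delta=1/(n+1)$. Corollary 3 gives $b\in\mathbb Q^R$, with $R=O(\log n)$, and a set $V_0$ such that
$$|V\setminus V_0|\le(1-c)(n+1)/2.\tag{5}$$
Every element of $V_0$ equals $m\cdot b$ for some $m\in\mathbb Z^R$ of length at most $M_0=\exp(\log^{O(1)}n)$. Set
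$$g=\lceil n^{1/6}\rceil,\quad z=g\log^2n,\quad h=e^{2z},\quad k=\lceil z\sqrt n\rceil,\quad M=hn^{2k}.$$

### 5.1 States

A *state* is a triple $(W,\Gamma,\rho)$. Here $W\ni b$ is a rational subspace, $\Gamma\subseteq W\cap\mathbb Z^R$ is a lattice spanning $W$, and $0<\rho\le1$. The *cost* of the state is
$$\Psi=\log\big(\det\Gamma/\rho^{\dim W}\big).$$
Orders of forms are taken on $\Gamma$. The *spread* of a form $\phi$ is $\rho|\phi|$. A form *represents* $w\in V$ if $\phi(b)=w$ and its order and spread are at most $M$. Consider the following condition.

**(S1)** For every nonzero form with $\phi(b)=0$, the product of the order and the spread exceeds $M^4$.

Under (S1), a speed $w$ has at most one representing form $\phi_w$. Denote its order by $q_w$. Call $w$ *tame* if it is represented with order and spread at most $n^2$, and *wild* otherwise. A state is *stable* if it satisfies (S1) and:

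**(S2)** Each prime divides $q_w$ for at most $g$ tame speeds $w$.

A tame speed is *settled* if its spread is at most $1/h$ and $q_w$ has no prime factor at most $z$. We divide the tame speeds into three kinds:

* *frozen*: settled, with $q_w=1$;
* *loose*: settled, with $q_w>1$;
* *critical*: tame but not settled.

We use three operations.

1. **Cut.** If $\phi$ violates (S1), intersect $W$ and $\Gamma$ with $\ker\phi$. A nonzero form of order $q$ satisfies
$$\det(\Gamma\cap\ker\phi)\le q|\phi|\det\Gamma.\tag{6}$$
So a cut raises $\Psi$ by at most $4\log M$.
2. **Prime step.** If (S1) holds and a prime $p$ violates (S2), replace $\Gamma$ by $p\Gamma$. This raises $\Psi$ by at most $2R\log n$.
3. **Round.** Multiply $\Gamma$ by $\prod_{p\le z}p^{\lfloor\log_pn^2\rfloor}$, and divide $\rho$ by $hn^2$. This raises $\Psi$ by $O(Rz\log n)$.

Under each operation, the restriction of a form has no larger spread, and its new order divides its old order. So tame, settled and frozen speeds keep these properties. A round settles every tame speed.

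There are at most $R$ cuts in total. A prime step removes a prime factor from the orders of more than $g$ tame speeds. There are therefore at most $2n\log_2n/g$ prime steps in total. In particular, cuts and prime steps always lead to a stable state.

Start from $(\mathbb R^R,\mathbb Z^R,1/(hM_0))$ and stabilise to get $\mathcal S_0$. Obtain $\mathcal S_{j+1}$ from $\mathcal S_j$ by performing a round and then stabilising. All of $V_0$ is frozen throughout. Each speed is critical in at most one $\mathcal S_j$.

### 5.2 Perturbing a time

**Lemma 7.** In any state $\mathcal S_j$, suppose that $\|wt^*\|\ge1/n$ for every frozen $w$. Then
$$\sum_{w\text{ critical}}\frac1{n\|q_wwt^*\|}\ge\frac c4,$$
where $1/0=\infty$.

*Proof.* Suppose not. We find a time at which every speed is at distance greater than $\delta$ from the origin, contradicting $\mathrm{ML}(V)\le\delta$.

**Step 1: two experiments.** Let $u$ be noise of scale $\rho$ on $W$, and put $\psi(\phi)=\mathbb E\,e(\phi(u))$. Define
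$$\Theta(x)=\sum_{\phi\text{ of order }1}\psi(\phi)e(\phi(x)).$$
By (1), only forms of spread less than $R$ contribute. The function $\Theta$ is nonnegative, since it is the density of $u$ modulo $\Gamma$. By (S1), the periodic function $s\mapsto\Theta(sb)$ has mean 1.

In the *real experiment*, choose $s$ with density $\Theta(sb)$ over a common period, and put $X_w=w(t^*+s)$.

In the *model experiment*, choose a uniform $\gamma\in\Gamma$ independent of $u$. Put $X_w=wt^*+\phi_w(u+\gamma)$ if $w$ is represented. Otherwise let $X_w$ be uniform modulo 1 and independent of everything else.

There are at most $n^3$ numbers $\|wt^*+i/q_w\|$ with $w$ loose and $i\in\mathbb Z$. Choose $\delta'\in(\delta,1/n)$ at distance more than $2n^{-7}$ from all of them, and from $\delta$ and $1/n$.

In both experiments, take independent copies $Z_w$ of $\zeta/h$, and *mark* $w$ if $\|X_w+Z_w\|\le\delta'$. Outside an event of probability $O(n^{15}h^{-2})=o(e^{-z})$, we have
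$$|Z_w|\le n^{-7}\text{ for all }w,\qquad\text{and, in the model, }|\phi_w(u)|\le n^{-7}\text{ for all settled }w.\tag{7}$$

Let $N$ be the number of marked loose speeds. The probability that nothing is marked is at least
$$\Phi=\mathbb P(N=0)-\sum_{w\text{ not loose}}\mathbb P(N=0,\ w\text{ marked}).$$
If nothing is marked and (7) holds in the real experiment, then $t^*+s$ is the required time. So it suffices to prove $\Phi\ge(c/4-o(1))e^{-z}$ in that experiment.

**Step 2: the two values of $\Phi$ differ by $o(e^{-z})$.** Let $T$ consist of at most $k$ tame speeds and at most one further speed $w_0$. We claim that all of $T$ is marked with the same probability in both experiments.

The probability of marking $w$, given $X_w$, is a trigonometric polynomial of degree at most $h$. It therefore suffices to compare the values of
$$\mathbb E\,e\Big(\sum_{w\in T}a_w(X_w-wt^*)\Big),\qquad a_w\in\mathbb Z,\ |a_w|\le h.$$
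In the real experiment, this is the sum of $\psi(\phi)$ over forms $\phi$ of order 1 and spread less than $R$ with $\phi(b)=\sum a_ww$.

Suppose first that $w_0$ is unrepresented and $a_{w_0}\ne0$. For any such $\phi$, the form
$$a_{w_0}^{-1}\Big(\phi-\sum_{w\ne w_0}a_w\phi_w\Big)$$
would have order at most $hn^{2k}=M$ and spread at most $R+khn^2\le M$. It would represent $w_0$. So no such $\phi$ exists, and both expectations vanish.

Otherwise put $\chi=\sum a_w\phi_w$. For any contributing $\phi$, the form $\phi-\chi$ vanishes at $b$ and has order and spread at most $M^2$. By (S1), $\phi=\chi$. Both expectations are therefore $\psi(\chi)$ if $\chi$ has order 1, and zero if not. This proves the claim.

We now use approximate inclusion–exclusion, as in Linial and Nisan [12]. With $T_k$ the Chebyshev polynomial, put
$$P(x)=T_k\Big(\frac{n+1-2x}{n-1}\Big)\Big/\,T_k\Big(\frac{n+1}{n-1}\Big).$$
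Then $P(0)=1$, and $|P(x)|\le2e^{-2k/\sqrt n}\le2e^{-2z}$ on $[1,n]$. By the claim, replacing $1_{N=0}$ by $P(N)$ makes the two values of $\Phi$ equal. So they differ by $O(ne^{-2z})$. From now on we work in the model.

**Step 3: the loose speeds.** We apply the local lemma to the prime components, as Hough [10] did for covering systems. For loose $w$, put
$$A_w=\{\|wt^*+\phi_w(\gamma)\|\le\delta'\}.$$
Let $A$ be the event that no $A_w$ occurs. When (7) holds, $A$ is equivalent to $N=0$, and no frozen speed is marked.

We have $\mathbb P(A_w)\le2/n+1/q_w\le2/z$. Each $A_w$ involves at most $2\log_2n$ primes, and by (S2) each prime is involved in at most $g$ of these events. Since $g\log n=o(z)$, the local lemma applies with $x_w=2\mathbb P(A_w)$. Moreover
$$\sum_wx_w\le4+2g\sum_{p\le n^2}1/p=o(z),$$
so $\mathbb P(A)\ge e^{-z}$.

For a set $\mathcal P$ of $O(\log n)$ primes, let $A^{\mathcal P}\supseteq A$ be the event that all the $A_w$ involving no prime of $\mathcal P$ fail. Only $O(g\log n)$ events have been omitted, so the local lemma gives
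$$\mathbb P(A^{\mathcal P})\le(1+o(1))\mathbb P(A).\tag{8}$$

**Step 4: the wild speeds.** If $w$ is unrepresented, then $X_w$ is uniform and independent of $\gamma$. By (1), the same holds if its spread exceeds $n^2$.

In the remaining case $q_w>n^2$. Choose a set $\mathcal P$ of $O(\log n)$ primes such that the part of $q_w$ supported on $\mathcal P$ exceeds $n^2$. Conditional on everything except the $\gamma_p$ with $p\in\mathcal P$, the variable $X_w+Z_w$ is uniform on more than $n^2$ equally spaced points. By (8), every wild speed therefore satisfies
$$\mathbb P(A,\ w\text{ marked})\le(1+o(1))(2/n+n^{-2})\,\mathbb P(A).$$
By (5), their total contribution is at most $(1-c+o(1))\mathbb P(A)$.

**Step 5: the critical speeds.** Let $w$ be critical, and put $q=q_w$. The function
$$G(y)=\mathbb P(|y+\phi_w(u)+Z_w|\le\delta')$$
is even, nonincreasing in $|y|$, and has integral $2\delta'$. In particular $G(y)\le\delta'/|y|$. We have
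$$\mathbb P(w\text{ marked})=\frac1q\sum_{i\in\mathbb Z}G(wt^*+i/q).$$
On each side of zero, the nearest term is at most $q\delta'/\|qwt^*\|$, and the other terms sum to at most $q\delta'$. Thus $w$ is marked with probability at most $3/(n\|qwt^*\|)$.

This event is independent of $A^{\mathcal P}$, where $\mathcal P$ is the set of primes dividing $q$. By (8) and our assumption, the critical speeds contribute at most $(3c/4+o(1))\mathbb P(A)$.

Combining Steps 3–5 gives $\Phi\ge(c/4-o(1))e^{-z}$, as required. ∎

### 5.3 Counting the rounds

By $\mathrm{LRC}(n-1)$, for any set of fewer than $n$ nonzero integers there is a time $t^*$ with $\|yt^*\|\ge1/n$ for every $y$ in the set. Lemma 7 therefore shows that each state $\mathcal S_j$ has a critical speed, unless every speed is frozen.

**Lemma 8.** Every speed is frozen after $O(n^{2/3}\log^3n)$ rounds.

*Proof.* Fix a power of two $\ell\le n$. Consider the states $\mathcal S_j$ in which the number of unsettled speeds, critical or wild, lies in $[\ell,2\ell)$. It suffices to show that there are $O(\ell^{2/3}\log^3n)$ of them. Together they have fewer than $2\ell$ critical speeds.

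Put $\sigma=\ell^{1/3}/\log^3n$. If $\sigma<1$, the bound $2\ell$ is enough. Otherwise let $s$ be the power of two in $(\sigma/2,\sigma]$, and put $a=\lceil\log^3n\rceil$. At most $2\ell/s$ of our states have more than $s$ critical speeds. We show that fewer than $as$ have at most $s$.

Suppose there are $as$ such states. An *item* is a pair consisting of one of these states and a value $y=q_ww$, where $w$ is critical in that state. Its *multiplicity* is the number of critical speeds in that state that give this value.

A given value occurs in at most two states. To see this, suppose $y=qw=q'w'$ occurs in $\mathcal S_j$ and in a later state, respectively. In $\mathcal S_j$, the form $(q/q')\phi_w$ represents $w'$ with order at most $n^2$ and spread at most $n^4$. So $w'$ is tame in $\mathcal S_{j+1}$ and settled afterwards.

For each power of two $\kappa\le s$, partition the $as$ states into $s/\kappa$ groups of $a\kappa$ states. Each group contains at most $as$ items with multiplicity in $[\kappa,2\kappa)$. Put the values of these items, and all their positive differences, into a set $U$. Doing this for every $\kappa$ and every group gives
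$$|U|\le\sum_\kappa\frac s\kappa(as)^2\le2a^2s^3<\ell.$$

At most $n-\ell$ speeds are frozen in the last of our states. Apply $\mathrm{LRC}(n-1)$ to these speeds together with $U$, obtaining a time $t^*$. Lemma 7 applies to $t^*$ in each of the $as$ states. The sums in that lemma therefore total at least $cas/4$.

On the other hand, fix $\kappa$ and a group. The distinct values $y$ of its items give points $yt^*$ that are $1/n$-separated modulo 1 from each other and from zero. Hence
$$\sum_y\frac1{n\|yt^*\|}=O(\log n).$$
Each value is counted at most $4\kappa$ times among these items. The total over all $\kappa$ and all groups is therefore
$$\sum_\kappa\frac s\kappa\,O(\kappa\log n)=O(s\log^2n).$$
For large $n$ this is less than $cas/4$, a contradiction. ∎

### 5.4 Conclusion

We reach a stable state in which every speed is frozen. Adding the costs of the initial state, the cuts, the prime steps and the rounds gives
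$$\Psi\ll R\log(hM_0)+R\log M+\frac{Rn\log^2n}{g}+Rz\,n^{2/3}\log^4n\ll n^{5/6}\log^7n.$$

We claim that the forms $\phi_w/w$ are all equal. This is the collision argument used in earlier finite reductions [17, 9].

Suppose not. Choose a rational $x\in W$ for which the numbers $r_w=\phi_w(x)/w$ are not all equal. Take two consecutive distinct values $r_v<r_{v'}$, and put
$$\tau=\frac{vr_v+v'r_{v'}}{v+v'}.$$
The rationals $\phi_w(x-\tau b)$ are all nonzero, and those for $v$ and $v'$ are opposite. By $\mathrm{LRC}(n-1)$, some real multiple $x^*$ of $x-\tau b$ satisfies $\|\phi_w(x^*)\|\ge1/n$ for every $w$.

Choose $t$ with density $\Theta(tb-x^*)$, which has mean 1 by (S1). Uniqueness of representing forms gives
$$\mathbb E\,e(wt-\phi_w(x^*))=\psi(\phi_w)=1-O(h^{-2}).$$
So some $t$ satisfies $\sum_w\|wt-\phi_w(x^*)\|^2=O(nh^{-2})$. At this time every $\|wt\|$ exceeds $1/(n+1)$. This contradiction proves the claim.

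Thus $\phi_w=w\phi$ for a single nonzero form $\phi$. Since $\gcd V=1$, the form $\phi$ is an integer combination of the $\phi_w$, so it has order 1. The lattice $\Gamma\cap\ker\phi$ lies in $\mathbb Z^R$, so its determinant is at least 1 (by convention, exactly 1 if it has rank zero). Now (6) gives $|\phi|\ge1/\det\Gamma$. Since $\rho|\phi_w|\le1$, we conclude that
$$w=\frac{|\phi_w|}{|\phi|}\le\frac{\det\Gamma}{\rho}\le e^{\Psi}\le\exp\big(Cn^{5/6}\log^7n\big)$$
for every $w\in V$. ∎
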